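# A universal bound for cosmetic surgeries and cosmetic crossing changes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact oriented 3-manifold bounded by an incompressible torus has at most 60 slopes that take part in purely cosmetic surgeries, and that any two of them are at distance at most 57. If the manifold is hyperbolic, they all have normalized length at most 7.5832. It follows that the generalized cosmetic crossing conjecture holds for every knot in $S^3$ in every order $|q|\ge 29$. The proof closes up the trace of a cosmetic surgery to a 4-manifold. We show that this manifold satisfies a strict inequality of Hitchin–Thorpe type which its topology does not allow.

## 1. Introduction

Manifolds are compact, connected and oriented, and $\cong$ denotes orientation-preserving homeomorphism.

A *crossing circle* $C$ for a knot $K\subset S^3$ is the boundary of a disk meeting $K$ in two points of opposite sign. It is *nugatory* if it bounds a disk in $S^3-K$. Let $K_q$ be the knot obtained by $q$ full twists along $C$. Lin's cosmetic crossing conjecture [Ki, Problem 1.58] says that $K_{\pm1}$ is isotopic to $K$ only if $C$ is nugatory. The generalized conjecture says the same for every $q\neq0$.

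By the Montesinos trick, both follow from Gordon's cosmetic surgery conjecture [Ki, Problem 1.81]. Let $N$ be a 3-manifold bounded by an incompressible torus. Call a slope $\mu$ *cosmetic* if $N(\mu)\cong N(\mu')$ for some slope $\mu'\ne\mu$. Gordon's conjecture says that there are no cosmetic slopes.

### Previous results

The crossing conjecture is known for the unknot [ST], two-bridge knots [To], fibered knots [Ka], and genus one knots with nontrivial Alexander polynomial [It]. Building on Lidman and Moore [LM], Boninger proved it for special alternating knots [Bo]. Lee [Le] recently proved the generalized conjecture whenever the branched double cover is an L-space.

Much less is known for arbitrary knots. Lee shows that a cosmetic crossing arc lifts to a null-homologous knot. Kotelskiy, Lidman, Moore, Watson and Zibrowius [KLMWZ] show that for non-nugatory $C$ the knots $K_n$ are pairwise distinct once $|n|$ exceeds a constant depending on $K$ and $C$.

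For a knot exterior in $S^3$, only the slopes $\pm2$ can be cosmetic [DLM]. A general hyperbolic $N$ has finitely many cosmetic pairs, and Futer, Purcell and Schleimer made this effective, following [BHW]. They showed that one slope of each pair has normalized length less than
$$\max\Big\{10.1,\ \sqrt{2\pi/\mathrm{sys}(N)+58}\Big\}$$
[FPS1], with slightly better constants in [FPS2]. This bound tends to infinity as the systole tends to zero. To my knowledge, no bound independent of the manifold or the knot was known for either conjecture.

### New results

**Theorem 1.** *Let $K\subset S^3$ be any knot and $C$ any non-nugatory crossing circle. There is a set $I$ of 29 consecutive integers such that, if $m\ne n$ and $K_m$ is isotopic to $K_n$, then $m,n\in I$. In particular:*

1. *the generalized cosmetic crossing conjecture holds for all knots and all $|q|\ge29$;*
2. *at most 28 of the ordinary crossing changes $K_n\to K_{n+1}$ preserve the knot type.*

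**Theorem 2.** *Let $N$ be any 3-manifold bounded by an incompressible torus. Any two cosmetic slopes are at distance at most 57, and there are at most 60 cosmetic slopes.*

Thus at most 60 inequivalent knots in a closed 3-manifold can have $N$ as their oriented exterior.

The main case is the following. The *normalized length* $\hat L$ is length on a cusp torus scaled to have area one.

**Theorem 3.** *Suppose in addition that $N$ is irreducible and that the JSJ piece containing $\partial N$ is hyperbolic. Then every cosmetic slope has $\hat L\le7.5832$.*

These theorems do not settle the conjectures. The orders $1\le|q|\le28$, including Lin's original case, remain open for general knots.

### Method

The arguments of [BHW, FPS1] show that a homeomorphism between two fillings preserves the core, which is why the systole enters. We do not try to control the homeomorphism. We use it only to close the surgery cobordism up to a 4-manifold $X$.

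Two long cosmetic slopes lie on a closed level curve of volume in Dehn surgery space. The flat connections along this curve compute $2\chi(X)+3\sigma(X)$. The Schläfli formula turns the geometric part of the answer into the integral of a positive function (Lemma 2.4). The resulting inequality contradicts Noether's formula for toric surfaces.

The Chern–Weil calculation is modelled on the formulas for the Chern–Simons and eta invariants of Dehn fillings in [NZ, Yo, KK, MN]. Viewing a cosmetic surgery as a self-cobordism is also the starting point of [DLM, Le]. The constant 7.5832 is that of Hodgson and Kerckhoff [HK2].

We use geometrization freely, along with standard facts about JSJ decompositions and Seifert fibrations [Ha]. We write $\|M\|$ for simplicial volume, scaled to agree with hyperbolic volume. It is additive under connected sums and gluings along incompressible tori, and subadditive under gluings along arbitrary tori. It drops strictly when a hyperbolic manifold is filled [Th].

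## 2. Level curves of volume

Let $J$ be a 3-manifold whose interior is hyperbolic of finite volume, and let $T$ be a boundary torus. Put $H=H_1(T;\mathbb Z)$. Let $\omega$ be either unimodular skew form on $H$, extended bilinearly to $H_{\mathbb C}$.

We deform the hyperbolic structure at $T$ and keep any other cusps complete. A structure with a Dehn surgery singularity at $T$, together with a direction on its axis, has a complex length function $h:H_{\mathbb R}\to\mathbb C$. This is a real-linear isomorphism. The *coefficient* of the structure is the vector $c$ with $h(c)=2\pi i$. Its *visual area* $\mathcal A$ is the area of $\mathbb C/h(H)$.

Define $a\in H_{\mathbb C}$ by
$$h(x)=2\pi i\,\omega(x,a).$$
Then $\omega(c,a)=1$, and $\operatorname{Im}a$ is a nonzero multiple of $c$. Reversing the axis negates $c$ and $a$. Hodgson's form of the Schläfli formula [CCGLS, §4.5] reads
$$d\,\mathrm{vol}=\pm2\pi^2\,\omega(\operatorname{Im}a,\ d\operatorname{Re}a).\tag{1}$$

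Put $k=3.3957$. On $1/\sqrt3\le z\le1$ the function
$$\mathcal A=k\,\frac{z(1-z^2)}{1+z^2}$$
decreases from a value $\mathcal A_0$ to $0$. We use it to regard $z$ as a function of $\mathcal A$.

**Theorem 2.1** (Hodgson–Kerckhoff [HK2, §5], extending [HK1, §5]). *Parametrize a ray in $H_{\mathbb R}$ by $\tau=4\pi^2/\hat L(c)^2$. The complete structure deforms through structures with coefficient $c(\tau)$, and the deformation can be continued as long as $\mathcal A<\mathcal A_0$. At each of these structures the tube radius exceeds $\operatorname{arctanh}(1/\sqrt3)$, and $c$ is a local coordinate on the deformation space. Moreover*
$$\lim_{\tau\to0}\frac{\mathcal A}{\tau}=1,\qquad \frac12\le\frac{d\log\mathcal A}{d\log\tau}\le\frac{1+z^2}{2z^2},\qquad \frac{d\,\mathrm{vol}}{d\log\tau}=-\frac{\mathcal A}4.\tag{2}$$

In their notation the inequalities are $-G\le du/dt\le\tilde G$. Here $t$ is proportional to $\tau$, $u=t/\mathcal A$, and
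$$\mathcal AG=\frac{1-z^2}{2z^2},\qquad \mathcal A\tilde G=\frac{1-z^4}{2z^2(3-z^2)}\le\frac12.$$
A complete cusp has coefficient $\infty$ and infinite tube radius, and contributes nothing to $\mathcal A$.

Write $V(c)$ for the decrease in volume from the complete structure.

**Lemma 2.2.** *There are a constant $V_0>0$ and an open set $\Omega=-\Omega\subset H_{\mathbb R}-\{0\}$, parametrizing a smooth family of these structures, with the following properties.*

1. *Each ray meets $\Omega$ in an open half-line. Along it, $V$ increases with nonzero derivative from $0$ at infinity to $V_0$.*
2. *The set $\Omega$ contains every $c$ with $\hat L(c)>7.5832$.*

*Proof.* Define
$$\theta(\mathcal A)=\frac k2(1-z^2)\exp\Big(-\frac{1-z^2}{1+z^2}\Big).$$
Differentiation gives $d\log\theta/d\log\mathcal A=2z^2/(1+z^2)$, and $\theta/\mathcal A\to1$ as $\mathcal A\to0$. Put
$$\tau_0=\theta(\mathcal A_0)=\frac{k}{3\sqrt e},\qquad V_0=\frac14\int_0^{\tau_0}\theta^{-1}(\tau)\,\frac{d\tau}\tau .$$
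Then $4\pi^2/\tau_0=57.5041\ldots<7.5832^2$.

Fix a ray. By the lower bound in (2), $\mathcal A$ tends to $\mathcal A_0$ at a finite parameter $\tau_1$. By the upper bound, $\theta(\mathcal A(\tau))/\tau$ is nonincreasing. Hence
$$\tau\,\tau_0/\tau_1\le\theta(\mathcal A(\tau))\le\tau\qquad(0<\tau<\tau_1).$$
The right inequality gives $\tau_1\ge\tau_0$, and $V<V_0$ for $\tau<\tau_0$. The left inequality gives $\lim_{\tau\to\tau_1}V\ge V_0$.

Let $\Omega$ be the set of coefficients reached with $V<V_0$. Near infinity the family is Thurston's. Since $c$ is a local coordinate throughout, the continuation depends smoothly on the ray. ∎

In particular, each level set of $V$ in $\Omega$ is a smooth closed curve that crosses every ray once, transversely.

**Lemma 2.3.** *If $\mu\in H$ is primitive and $\mu\notin\Omega$, then $\|J(\mu)\|\le\|J\|-V_0$.*

*Proof.* The points of $\Omega$ on the ray through $\mu$ give cone structures on $J(\mu)$ with angle less than $2\pi$. Their volumes tend to $\|J\|-V_0$. It suffices to show that each has volume at least $\|J(\mu)\|$.

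Replace a tube around the singular locus by the nonsingular hyperbolic tube with the same flat boundary and meridian. The new tube has smaller radius. Likewise replace each cusp by a nonsingular tube, with any chosen meridian.

A tube of radius $R$ and boundary area $A$ has volume $\frac A2\tanh R$ and boundary mean curvature $2\coth2R$. A cusp is the case $R=\infty$. So each replacement lowers the volume and raises the mean curvature.

Near a seam the metric is $dr^2+e^{2\varphi(r)}dx^2+e^{2\psi(r)}dy^2$, with $r$ increasing away from the core. Its scalar curvature is
$$-2\big(\varphi''+\psi''+\varphi'^2+\varphi'\psi'+\psi'^2\big).$$
Since $\varphi'+\psi'$ jumps down at the seam, this is at least $-6$ as a distribution. The quadratic form is convex, so mollifying $\varphi$ and $\psi$ preserves the inequality. Patching back away from the seam gives smooth metrics with scalar curvature at least $-6-\varepsilon$ and almost the same volume.

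By Perelman's work, a closed 3-manifold $M$ with scalar curvature at least $-6$ has volume at least $\|M\|$ [AST]. So the cone volume is at least $\|M\|$ for every closed Dehn filling $M$ of $J(\mu)$. By geometrization and the hyperbolic Dehn surgery theorem, the supremum of these numbers is $\|J(\mu)\|$. ∎

We will use an elementary fact. Along any path from $x$ to $y$ inside a complex affine line of $H_{\mathbb C}$, the integral of $\omega(a,da)$ is $\omega(x,y)$. In particular,
$$\omega(x,y)+\omega(y,w)=\omega(x,w)\quad\text{for collinear }x,y,w.\tag{3}$$

**Lemma 2.4.** *Let $\mu_1,\mu_2\in\Omega$ satisfy $V(\mu_1)=V(\mu_2)$ and $\Delta:=\omega(\mu_1,\mu_2)>0$. Let $\gamma$ be the arc of the level curve from $\mu_1$ to $\mu_2$ in the cone they span. Put $a_i=a(\mu_i)$, $m=(\mu_2-\mu_1)/\Delta$, and*
$$\kappa=\omega(a_1,m)+\omega(m,a_2)-\int_\gamma\omega(a,da).$$
*Then $\kappa$ is real and $0<\Delta\kappa<4$.*

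*Proof.* Along $\gamma$, the function $s=\omega(c,m)$ is positive and equals $1$ at both ends. The form $B=\omega(c,dc)$ is positive. Since $\omega(c,a)=1$, we can write
$$a=m/s+\beta c,\qquad \operatorname{Im}\beta\neq0 .$$
Expanding gives
$$\omega(a,da)=-d\beta-2\beta\,\frac{ds}s+\beta^2B .$$
Volume is constant on $\gamma$, so (1) gives $\omega(c,d\operatorname{Re}a)=0$. This says that $ds/s=(\operatorname{Re}\beta)B$. Therefore
$$\omega(a,da)=-d\beta-|\beta|^2B .$$
Also $\omega(a_1,m)=\beta(\mu_1)$ and $\omega(m,a_2)=-\beta(\mu_2)$. The endpoint terms cancel, and
$$\kappa=\int_\gamma|\beta|^2B>0 .$$

Apply the same argument to the pair $(\mu_2,-\mu_1)$, with arc $\gamma'$ and $m'=-(\mu_1+\mu_2)/\Delta$. We get
$$\kappa'=\omega(a_2,m')+\omega(-m',a_1)-\int_{\gamma'}\omega(a,da)>0 .$$
The points $m,a_2,m'$ lie on the line $\omega(\mu_2,\cdot)=1$. The points $-m',a_1,m$ lie on the line $\omega(\mu_1,\cdot)=1$. Using (3) and $a(-c)=-a(c)$, we obtain
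$$\kappa+\kappa'=2\,\omega(m,m')-\frac12\oint\omega(a,da),$$
where the integral is over the whole level curve.

That curve bounds a disk in $\Omega\cup\{\infty\}$. This deformation space is a complex curve on which $a$ is holomorphic, so the integral vanishes. Since $\omega(m,m')=2/\Delta$, we conclude that $\kappa+\kappa'=4/\Delta$. ∎

## 3. The closed 4-manifold

Let $\partial N=T$, and let $Y_i=N(\mu_i)$ for distinct slopes $\mu_1,\mu_2$. Suppose $\phi:Y_2\to Y_1$ is an orientation-preserving diffeomorphism. Choose $\omega$ so that $\Delta=\omega(\mu_1,\mu_2)>0$. Subdivide the cone spanned by the $\mu_i$ by lattice vectors
$$\mu_1=v_0,\ v_1,\ \dots,\ v_n=\mu_2,\qquad\omega(v_j,v_{j+1})=1 .$$

Identify $T$ with the group $G=H_{\mathbb R}/H$. Let $\Pi$ be a polygon with sides $d_1,e_0,\dots,e_n,d_2,b$, in that order. Form $Z$ from $G\times\Pi$ by collapsing the circles of slope $v_j$ over $e_j$.

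This is a compact invariant piece of the smooth toric surface whose fan has rays $v_0,\dots,v_n$ [Fu]. We give it the complex orientation. Over $d_i$ lies a solid torus with meridian $\mu_i$, and over $b$ lies $T\times[1,2]$. Thus
$$W=(N\times[1,2])\cup Z$$
is a cobordism from $Y_1$ to $Y_2$. It has one 2-handle for each of the $n$ fixed points of $G$.

Attach $Y_2\times[2,3]$ to $W$ and glue the two ends by $\phi$. Since $\phi$ preserves orientation, the result is a closed orientable 4-manifold $X$. Orient it compatibly with $Z$.

**Lemma 3.1.** *We have $2\chi(X)+3\sigma(X)=\delta-n$ with $\delta\in\{0,6\}$.*

*Proof.* We have $\chi(X)=n$, and $\sigma(X)=\sigma(W)$ by Novikov additivity. The intersection form of $W$ has rank at most $n$. The $n-1$ spheres over $e_1,\dots,e_{n-1}$ resolve a cyclic quotient singularity, so they span a negative definite subspace. Thus $-n\le\sigma(X)\le2-n$. Finally, $\sigma(X)\equiv\chi(X)\pmod2$. ∎

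### Connections with vanishing characteristic form

Let $E=\Lambda^+X\otimes\mathbb C$. For any complex-linear connection on $E$ with curvature $F$,
$$2\chi(X)+3\sigma(X)=p_1(\Lambda^+X)[X]=-\frac1{8\pi^2}\int_X\operatorname{tr}F^2.\tag{4}$$

Extend the interval coordinate to a circle-valued Morse function $t$ on $X$. Choose it to be $G$-invariant on $Z$, with the $n$ fixed points as its critical points. Use a metric that is invariant and Hermitian on $Z$. Away from the critical points, $\xi\mapsto(dt\wedge\xi^\flat)^+$ identifies $E$ with the complexified tangent bundle of the levels.

There are three situations in which we can make $\operatorname{tr}F^2$ vanish.

**(V1) Hyperbolic levels.** The complexified tangent bundle of a hyperbolic 3-manifold is its bundle of local Killing fields, so it has a canonical flat connection [HK2, §2]. If a connection on $E$ restricts to this one on each level, then $F$ is divisible by $dt$. Hence $\operatorname{tr}F^2=0$.

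**(V2) Local circle actions** (Bott's argument [Bt]). Suppose a local circle action preserves the levels. Call a connection *basic* if it is invariant and its covariant derivative along the generating field $\xi$ is the Lie derivative. Then $\iota_\xi F=0$, so $\operatorname{tr}F^2=0$.

Basic connections exist locally wherever $\xi\ne0$. They also exist near a fixed point at which the circle acts trivially on the fibre of $E$, since there is then an invariant local frame. They can be patched by invariant partitions of unity. On a bundle of affine tori over a surface, a connection pulled back from the surface is basic for every circle of translations.

**(V3) Cusps.** Near a family of horospherical tori, the flat connections are invariant under translations. They preserve the flag formed by the parabolic Killing fields at the cusp and all Killing fields fixing the cusp. Choose the $dt$ component to be invariant and to preserve this flag too.

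In an adapted invariant frame the connection is $d+A_0+A_1$. Here $A_0$ is triangular and pulled back from the two-dimensional space of tori. The term $A_1$ consists of the components along the tori, and is strictly triangular because translations act unipotently. For any cutoff function $\rho$, the connection $d+A_0+\rho A_1$ has
$$\operatorname{tr}F^2=\sum_j\big(d(A_0)_{jj}\big)^2=0.$$
This interpolates between (V1) and a connection pulled back from the space of tori.

To apply these observations, thicken the JSJ tori of $Y_1$ and $Y_2$ to collars $T^2\times I$, and make the following choices.

- Give each hyperbolic piece its metric, truncated along horotori of one fixed small area.
- Give each Seifert piece the local circle action along its fibres. For the twisted $I$-bundle $\mathbb K$ over the Klein bottle, use the fibration over the Möbius band.
- Give each collar a translation action compatible with the two adjacent pieces.

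We will only need this when $Y_i$ is hyperbolic, or has JSJ tori and is not a torus bundle cut along its fibre. By Mostow–Prasad rigidity and uniqueness of Seifert fibrations, we can then choose $\phi$ to be *standard*. This means that it is isometric on hyperbolic pieces, respects the local circle actions, and is affine on each torus of each collar. For a standard $\phi$, all these structures match across the gluing.

### The characteristic number

**Proposition 3.2.** *Suppose $N$ is irreducible with incompressible boundary, and its JSJ piece $J\supset T$ is hyperbolic. Suppose $\mu_1,\mu_2$ satisfy the hypotheses of Lemma 2.4, and $\phi$ is standard. Put $m_j=v_{j+1}-v_j$. Then*
$$2\chi(X)+3\sigma(X)=\omega(a_1,m_0)+\sum_{j=1}^{n-1}\omega(m_{j-1},m_j)+\omega(m_{n-1},a_2)-\int_\gamma\omega(a,da).$$

*Proof.* **Outside $Z$.** Both $J(\mu_i)$ are hyperbolic, so the JSJ tori of $Y_i$ are those of $N$. Parametrize $\gamma$ by $t\in[1,2]$, stationary near the ends. Give $J\times\{t\}$ the corresponding hyperbolic structure, with a tube at $T$ removed and the cusps truncated. Choose the identifications with $J$ so that the isometric torus actions near $\partial J$ are independent of $t$. Identify the solid torus over $d_i$ equivariantly with the tube in $J(\mu_i)$.

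Use (V1) on the hyperbolic pieces, (V2) on the Seifert pieces and collars, and (V3) between them. This gives a connection outside $Z$ with $\operatorname{tr}F^2=0$.

**On $\partial Z$.** The Killing fields on a tube split into three parallel line bundles: those preserving the axis, and the two root spaces. A translation $x\in H_{\mathbb R}$ acts on these with eigenvalues $1,e^{h(x)},e^{-h(x)}$. So away from the two cores there is a $G$-invariant frame in which the connection is
$$d+\operatorname{diag}(0,h,-h).\tag{5}$$
Here $h$ is regarded as an invariant 1-form. Along $T\times[1,2]$ we choose the $dt$ component to vanish in this frame.

**Inside $Z$.** We have $E=\mathbb C\oplus\mathcal L\oplus\mathcal L^{-1}$, where $\mathcal L$ is the anticanonical bundle. It has an invariant holomorphic section vanishing simply along each toric divisor. Let $s$ be the associated unit section on the complement of the divisors.

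A smooth function $a:\Pi\to H_{\mathbb C}$ defines an invariant 1-form $\omega(\cdot,a)$ on $G\times\Pi$, and hence a connection
$$\nabla s=2\pi i\,\omega(\cdot,a)\otimes s.$$
It extends across the divisor over $e_j$ provided $\omega(v_j,a)=1$ near $e_j$.

Choose $a$ to satisfy these conditions, to equal $a_i$ on $d_i$, and to follow $a|_\gamma$ on $b$. At the vertex $e_j\cap e_{j+1}$ its value is necessarily $m_j$. The induced connection on $E$ has the form (5) on $\partial Z$.

The two connections on $\partial Z$ therefore differ by a $G$-equivariant automorphism of $E|_{\partial Z}$. This automorphism extends over the cores, because in both splittings the meridian circle acts there with weights $0,1,-1$.

The orbit space $\partial Z/G$ is an arc, so an equivariant automorphism is a path in $GL_3(\mathbb C)$ with diagonal endpoints. The diagonal subgroup is connected and surjects onto $\pi_1GL_3(\mathbb C)$. Hence the automorphism is homotopic to the identity and extends over $Z$. After applying it, the connections agree on $\partial Z$, and we can use them to compute (4).

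**The integral.** Only $Z$ contributes. Let $x_1,x_2$ be the coordinates on $G$ given by the basis $v_0,v_1$, and write $\omega(\cdot,a)=u_1\,dx_1+u_2\,dx_2$. The integrand in (4) is the square of the Chern form of $\mathcal L$, namely
$$2\,du_1\wedge dx_1\wedge du_2\wedge dx_2.$$
The complex orientation is $dy_1\wedge dx_1\wedge dy_2\wedge dx_2$, for coordinates $y$ on $\Pi$ in which $e_0,\dots,e_n$ occur counterclockwise. So the integral is
$$2\int_\Pi du_1\wedge du_2=\oint_{\partial\Pi}\omega(a,da).$$
Along $\partial\Pi$, the function $a$ passes through $a_1,m_0,\dots,m_{n-1},a_2$, with each step inside an affine line. It then returns along $\gamma$. This gives the formula. ∎

## 4. Proof of Theorem 3

Suppose $N(\mu_1)\cong N(\mu_2)$ for distinct slopes, with $\hat L(\mu_2)>7.5832$. By Lemma 2.2, $\mu_2\in\Omega$. So $J(\mu_2)$ is hyperbolic and
$$\|N(\mu_2)\|=\|N\|-V(\mu_2)>\|N\|-V_0.$$
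If $\mu_1\notin\Omega$, then Lemma 2.3 and subadditivity give $\|N(\mu_1)\|\le\|N\|-V_0$, a contradiction. Hence $\mu_1\in\Omega$ and $V(\mu_1)=V(\mu_2)$. Lemma 2.4 and Proposition 3.2 now apply.

For $0<j<n$ define integers $b_j$ by $v_{j-1}+v_{j+1}=b_jv_j$. Put $r=\omega(v_1,\mu_2)$ and $r'=\omega(\mu_1,v_{n-1})$. Direct calculation gives
$$\omega(m_{j-1},m_j)=2-b_j,\qquad\omega(m,m_0)=1-\frac{1+r}\Delta,\qquad\omega(m_{n-1},m)=1-\frac{1+r'}\Delta .$$
The points $a_1,m,m_0$ are collinear, and so are $m_{n-1},m,a_2$. By (3), Lemma 3.1 and Proposition 3.2,
$$\delta-n=\kappa+\sum_{j=1}^{n-1}(2-b_j)+2-\frac{2+r+r'}\Delta.\tag{6}$$

Define one more integer $b_n$ by
$$\sum_{j=1}^n(3-b_j)=\delta.\tag{7}$$
Then (6) becomes
$$b_n\Delta-r-r'=2-\Delta\kappa .$$

Put $v_{n+1}=b_nv_n-v_{n-1}$. Since $\omega(v_n,v_{n+1})=1$, there is $A\in SL(H)$ with $Av_0=v_n$ and $Av_1=v_{n+1}$. Its trace is
$$\operatorname{tr}A=\omega(Av_0,v_1)+\omega(v_0,Av_1)=b_n\Delta-r-r'=2-\Delta\kappa .$$
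By Lemma 2.4, $|\operatorname{tr}A|<2$. So $A$ has order $\ell\in\{3,4,6\}$. Since $\omega(v_0,Av_0)>0$, it is conjugate in $SL_2(\mathbb R)$ to the positive rotation through $2\pi/\ell$.

The images of $v_0,\dots,v_{n-1}$ under the powers of $A$ therefore form a complete nonsingular fan. Its sequence of integers $b_j$ is $b_1,\dots,b_n$ repeated $\ell$ times. Every complete nonsingular fan in the plane satisfies $\sum(3-b_j)=12$ [Fu, §2.5]. By (7),
$$\delta=12/\ell\in\{2,3,4\}.$$
This contradicts $\delta\in\{0,6\}$. ∎

**Remark.** The fillings must be closed. Ren [Re] constructs long purely cosmetic fillings on manifolds with extra unfilled cusps, in which the two slopes are related by a rotation of finite order. He also shows that his construction cannot produce closed examples.

## 5. Proof of Theorem 2

By uniqueness of oriented prime decompositions, we may assume that $N$ is irreducible. Let $J$ be the JSJ piece containing $\partial N$. We write $\Delta(\cdot,\cdot)$ for the distance between slopes.

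Suppose first that $J$ is Seifert fibered and $N$ is not. Then $J$ has at least two boundary tori, and its base orbifold has negative Euler characteristic. Let $f$ denote the fibre slope on any of its boundary tori.

Call $\mu$ *compressing* if $J(\mu)$ has compressible boundary. This happens exactly when $\mu=f$, or when $J$ is a cable space and $\Delta(\mu,f)=1$. For all other slopes, $N(\mu)$ is Haken.

**Proposition 5.1.** *In this situation every cosmetic slope is compressing.*

*Proof.* Suppose $Y_1=N(\mu_1)\cong N(\mu_2)=Y_2$, where the slopes are distinct and $\mu_2$ is not compressing.

**Step 1: the other slope is not compressing.** For a 3-manifold $M$ with empty or toral boundary, consider the Seifert pieces with hyperbolic base in its prime summands. Let $x(M)$ be the sum of $-\chi^{\mathrm{orb}}$ over their bases. Order the pairs $\mathbf c(M)=(\|M\|,x(M))$ lexicographically. This complexity is additive under gluing along incompressible tori. Let $\mathbf c_0$ be its sum over the pieces of $N$ other than $J$. Then $\mathbf c(Y_2)\ge\mathbf c_0$.

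Suppose $\mu_1$ is compressing. Then $J(\mu_1)$ is a connected sum of solid tori, lens spaces and copies of $S^1\times S^2$. Attach these solid tori to the remaining pieces one at a time.

Filling a hyperbolic piece lowers $\|\cdot\|$ strictly, and no later step can raise it. Filling a Seifert piece does not raise its $x$, and lowers it strictly if it was positive. The result is either a Seifert piece with empty or incompressible boundary or, up to summands of complexity zero, more solid tori to attach.

Hence $\mathbf c(Y_1)<\mathbf c_0$ unless every other piece adjacent to $J$ is a copy of $\mathbb K$. In that case $Y_1$ is a connected sum of manifolds covered by $S^3$ or $S^2\times\mathbb R$, whereas $Y_2$ is aspherical. So $\mu_1$ is not compressing.

Now $x(J(\mu_i))=x(J)-1/\Delta(\mu_i,f)$. By additivity these two numbers are equal, so $\Delta(\mu_1,f)=\Delta(\mu_2,f)$.

**Step 2: the case $x(J(\mu_i))>0$.** The JSJ tori of $Y_i$ are those of $N$. On each boundary torus of a Seifert piece with hyperbolic base, the neighbouring piece determines a real slope transverse to the fibre. For a hyperbolic neighbour, take the perpendicular to the fibre in the cusp metric. For a Seifert neighbour, take its fibre slope, using the Möbius band fibration for $\mathbb K$.

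These slopes define a real relative Euler number for the piece. The sum over all such pieces is an invariant of the oriented manifold. Only the term for $J(\mu_i)$ depends on $i$. If $\mu=p\,s+p'f$ for a fixed section slope $s$, that term is a constant plus $\pm p'/p$. It determines $\mu$, which is a contradiction.

**Step 3: the case $x(J(\mu_i))=0$.** Now $J(\mu_i)$ is $T^2\times I$ or $\mathbb K$, and $\Delta(\mu_i,f)\in\{1,2\}$. So the $\mu_i$ differ by a power of the Dehn twist along $f$.

Twisting along a vertical annulus in $J$ shows that $Y_2$ is obtained from $Y_1$ by regluing along a torus $S$. Here $S=T^2\times\{\frac12\}$ or $S=\partial\mathbb K$. The regluing map is
$$U(y)=y+n\,\omega(f,y)f,$$
where $\omega$ is now the intersection form of $S$, with its sign chosen so that $n>0$.

Suppose the two ends of $T^2\times I$ are glued to each other. Then the $Y_i$ are torus bundles with monodromies $g$ and $Ug$. We have $gf\ne\pm f$ because $N$ is not Seifert fibered. So the traces differ and $Y_1\not\cong Y_2$.

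In the remaining cases, each side of $S$ gives it a *marking*. This is a cusp shape, a fibre slope, or, for $\mathbb K$, the ordered pair of its two fibre slopes, which are at distance one. Write the markings as $(P,Q)$ in $Y_1$ and $(P,UQ)$ in $Y_2$.

By minimality of the JSJ decomposition, $f$ is not a fibre slope of any piece adjacent to $J$. Consequently:

> (∗) An element of $SL(H_1S)$ preserving $P$ or $Q$ has trace in $[-2,2]$. If it also preserves the slope $f$, it is $\pm1$.

The torus $S$ fails to be a JSJ torus exactly when fibre slopes from its two sides coincide. Since $Y_1$ and $Y_2$ have the same number of JSJ tori, this happens in both or in neither.

*Step 3a: it happens in both.* There are fibre slopes $\alpha,\alpha'$ of the first side and $\beta,\beta'$ of the second, with $\alpha=\beta$ and $\alpha'=U\beta'$. None of them is $f$. So we cannot have both $\alpha=\alpha'$ and $\beta=\beta'$.

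Suppose exactly one of these two equalities holds. Then the bases of the merged Seifert pieces differ by replacing $D^2(2,2)$ with a Möbius band. By the classification of Seifert manifolds, these pieces are not homeomorphic. All other pieces agree, so $Y_1\not\cong Y_2$.

Suppose neither holds. Then both sides are $\mathbb K$, and the $Y_i$ are aspherical Seifert manifolds with fibres $\alpha$ and $\alpha'$. Orient these so that $\omega(\alpha,\alpha')=1$. The number $\omega(\alpha,U^{-1}\alpha')$ is $\pm1$ and differs from $\omega(\alpha,\alpha')$, so it is $-1$.

For either fibration of $\mathbb K$, the other fibre slope bounds a horizontal surface. Up to a common sign, the Euler numbers are therefore
$$e(Y_1)=\omega(-U^{-1}\alpha',\alpha')=n\,\omega(f,\alpha')^2>0,$$
$$e(Y_2)=\omega(U\alpha,-\alpha)=-n\,\omega(f,\alpha)^2<0 .$$
The Euler number of an aspherical Seifert manifold is an oriented invariant, so again $Y_1\not\cong Y_2$.

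*Step 3b: $S$ is a JSJ torus in both.* The regluing is a surgery on a curve of slope $f$ in $S$, changing its meridian $\mu$ to $\mu+nf$. Apply the construction of Section 3 to this surgery, with $v_j=\mu+jf$ and a standard $\phi$.

The circle action along $f$ on the collar of $S$ extends over $Z$. Since $f=v_{j+1}-v_j$, its fixed points are isolated and have weights $(1,-1)$. It therefore acts trivially on the fibres of $E=\mathbb C\oplus\mathcal L\oplus\mathcal L^{-1}$ at those points.

So (V2) applies to the whole part of $W$ swept out by this collar. We take the connection there to be basic for all translations near its boundary, and use (V1)–(V3) elsewhere as before. Then $\operatorname{tr}F^2=0$ on all of $X$. By (4) and Lemma 3.1, $n=6$.

All other JSJ tori have the same markings in $Y_1$ and $Y_2$. So the marked tori $(S;P,Q)$ and $(S;P,UQ)$ are isomorphic. The isomorphism $g$ either preserves the sides and has determinant $1$, or exchanges them and has determinant $-1$. Put $g'=U^{-1}g$. Then
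$$\operatorname{tr}g-\operatorname{tr}g'=\pm6\,\omega(f,gf).\tag{8}$$

In the first case, $gP=P$ and $g'Q=Q$. By (∗) and (8), $\omega(f,gf)=0$. So $g$ and $g'$ both preserve the slope $f$, and both are $\pm1$. This contradicts $U\ne\pm1$.

In the second case, $gQ=P$ and $g'P=Q$, so $g'g$ preserves $Q$. From $g^2=(\operatorname{tr}g)g+1$ we get
$$\operatorname{tr}(g'g)=\operatorname{tr}g\,\operatorname{tr}g'+2.$$
Thus $-4\le\operatorname{tr}g\,\operatorname{tr}g'\le0$. The two traces are congruent modulo $6$, so one of them is zero. Hence $g$ or $g'$ is an involution. This gives $UQ=Q$ or $UP=P$, contradicting (∗). ∎

### Completion of the proof

Let $\mathcal E(N)$ be the set of slopes that are cosmetic or have reducible filling. We show by induction on the number of JSJ pieces that any two slopes in $\mathcal E(N)$ are at distance at most 57.

*Case 1: $J$ is hyperbolic.* A slope with $\hat L>7.5832$ has irreducible filling, and it is not cosmetic by Theorem 3. So for $\mu,\mu'\in\mathcal E(N)$,
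$$\Delta(\mu,\mu')\le\hat L(\mu)\hat L(\mu')\le7.5832^2<58 .$$

*Case 2: $N$ is Seifert fibered.* Distinct non-fibre slopes give distinct Euler numbers, so no aspherical filling is cosmetic. For the same reason, an orientation-preserving homeomorphism of $N$ fixes every slope.

A cosmetic filling with finite fundamental group would thus give a knot with exterior $N$ that is not determined by its oriented complement. In a manifold with finite fundamental group, every knot whose exterior is irreducible and not a solid torus is so determined ([Le, Theorem 1.5]; see [Ma] for the non-hyperbolic case used here).

Hence $\mathcal E(N)$ consists of reducible slopes. Any two reducible slopes are at distance at most one [GL].

*Case 3: $J$ is Seifert fibered and $N$ is not.* By Proposition 5.1, every slope in $\mathcal E(N)$ is compressing. If $J$ is not a cable space, then $\mathcal E(N)\subset\{f\}$.

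Otherwise let $w\ge2$ be the order of the singular fibre of $J$, and let $N'$ be the rest of $N$. If $\Delta(\mu,f)=1$, then $N(\mu)=N'(\bar\mu)$ for a slope $\bar\mu$ with $\Delta(\bar\mu,f)=w$. Twisting along a vertical annulus shows that
$$\Delta(\bar\mu_1,\bar\mu_2)=w^2\Delta(\mu_1,\mu_2).$$

We claim that $\mu\in\mathcal E(N)-\{f\}$ implies $\bar\mu\in\mathcal E(N')$. This is immediate unless
$$N(\mu)\cong N(f)=L\,\#\,N'(f),$$
where $L$ is a lens space of order $w$. If this manifold is reducible, the claim holds. If not, then $N'(f)=S^3$ and $N'(\bar\mu)\cong L$. But then both the numerator and the denominator of the surgery coefficient $\bar\mu$ are $\pm w$, which is impossible.

By induction, slopes in $\mathcal E(N)-\{f\}$ are at mutual distance at most $57/w^2$. Each is at distance one from $f$. This completes the induction.

Finally, distinct slopes at distance less than 59 have distinct images in $\mathbb P^1(\mathbb F_{59})$, as in [Ag]. Hence $|\mathcal E(N)|\le60$. ∎

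## 6. Proof of Theorem 1

We follow the reduction used in [LM] and [Bo, Appendix]. Let $B$ be a ball around an arc in the crossing disk joining its two intersections with $K$. Let $N$ be the double cover of the complementary ball, branched along $K$.

The circle $C$ is isotopic to a curve in $\partial B-K$. This curve lifts to two parallel curves on $\partial N$, of slope $\lambda$, say. A full twist lifts to two Dehn twists. So the oriented branched double covers are
$$\Sigma(K_n)=N(\mu+2n\lambda),\qquad\Delta(\mu,\lambda)=1 .$$
The slopes for $K_m$ and $K_n$ are at distance $2|m-n|$.

Suppose $\partial N$ is incompressible. By Theorem 2, any two integers $n$ whose slopes are cosmetic differ by at most 28. This gives the set $I$.

Suppose instead that a slope $\nu$ bounds a disk, so that $N=(S^1\times D^2)\,\#\,Y$. Assume $K_m$ and $K_n$ are isotopic with $m\neq n$. We show that $C$ is nugatory.

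Put $p=\omega(\mu,\nu)$ and $p'=\omega(\lambda,\nu)$. Then
$$\det K_n=|H_1(Y)|\,|p+2np'|,$$
so $p$ and $|H_1(Y)|$ are odd. The filling $N(\lambda)$ is the branched double cover of the oriented resolution, which has two components. Its determinant is even, so $p'$ is even.

The equality $\det K_m=\det K_n$ gives $p'=0$ or $p=-(m+n)p'$. Parity excludes the second possibility. Hence $\nu=\lambda$.

By the equivariant loop theorem [MY], $\lambda$ bounds a disk that is either preserved by the covering involution or disjoint from its image. In the first case the involution reverses the boundary of the disk, since it acts as $-1$ on $H_1(\partial N)$. It therefore exchanges the two sides, and a parallel copy of the disk is disjoint from its image.

In either case we obtain a disk that projects to an embedded disk in $S^3-K$ with boundary isotopic to $C$. So $C$ is nugatory, contrary to hypothesis. ∎
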